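\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathbb{P}^1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\cl}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}

\title{Critical points of random branched coverings\\ and the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
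\maketitle

\begin{abstract}
Volume forms on a closed Riemann surface $\Sigma$ of genus $g$ and on $\CP$ define the $L^2$-metric on the space of degree $d$ branched coverings $\Sigma\to\CP$. We show that a covering drawn from the volume of this metric is a meromorphic function interpolating $2d+1-g$ independent random values at independent random nodes. We then prove that its critical points minus its nodes converge, without any normalization, to the Laplacian of the Gaussian free field, shifted by an explicit curvature term. The covariance depends only on the conformal structure of $\Sigma$. We also prove that this interpolation is local: near a given point, the covering is determined up to a small error by the nearby data.
\end{abstract}

\section*{Introduction}

Let $\Sigma$ be a closed Riemann surface of genus $g$ and let $\M_d(\Sigma)$ be the space of holomorphic maps $u:\Sigma\to\CP$ of degree $d$. Each of these maps has $2d+2g-2$ critical points, which we always count with multiplicity. Ancona \cite{anc} asked where these points lie when $u$ is random. For a probability measure built from Fubini--Study volumes on the fibers of $\M_d(\Sigma)\to\mathrm{Pic}^d(\Sigma)$, he proved that they equidistribute, with exponential estimates. For random matrices and Coulomb gases, the term which follows equidistribution is a conformally invariant random field.
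\begin{center}
\emph{Is there a conformally invariant field behind the critical points of a random branched covering?}
\end{center}
We show that there is one when $\M_d(\Sigma)$ is given its Riemannian volume. Fix smooth volume forms $\omega$ on $\Sigma$ and $\sigma$ on $\CP$, both of mass $1$. A tangent vector to $\M_d(\Sigma)$ at $u$ is a holomorphic section $\xi$ of $u^*T\CP$, and the \emph{$L^2$-metric} is $\|\xi\|^2=\int_\Sigma|\xi|_\sigma^2\,\omega$.

The volume of this metric has an elementary description, see Proposition \ref{interp}. Put $n=2d+1-g$ and draw independent pairs $(x_1,y_1),\dots,(x_n,y_n)$ with law $\omega\otimes\sigma$. We call the $x_i$ the \emph{nodes} and the pairs the \emph{data}. Choose $u$ uniformly among the finitely many solutions in $\M_d(\Sigma)$ of
$$u(x_i)=y_i,\qquad i=1,\dots,n.$$
Then the law of $u$ is exactly the normalized $L^2$-volume. For $g=0$, the map $u$ is the classical rational interpolant of the data.

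Let $\kappa$ be the Gauss curvature form of $\omega$, normalized to have mass $2-2g$, and put $\Dir(f)=\frac1{4\pi}\int_\Sigma|\nabla f|^2\omega$. Our main result is the following.

\begin{thm}\label{main}
For every $\Sigma$, $\omega$, $\sigma$ and every $f\in\mathcal C^\infty(\Sigma,\R)$, we have the convergence in law
$$\sum_{x\in\Crit(u)}f(x)-\sum_{i=1}^nf(x_i)\ \xrightarrow[d\to\infty]{}\ \mathcal N\Big(-\frac32\int_\Sigma f\kappa,\ \Dir(f)\Big).$$
\end{thm}

The left-hand side is linear in $f$, so the convergence holds jointly for finitely many test functions. The centered limit is the Laplacian of the Gaussian free field, with the same constant as for the Ginibre ensemble \cite{rv}. It depends neither on $\omega$ nor on $\sigma$. The same field governs the fibers of $u$, for instance its poles, and its energy density.

\begin{thm}\label{fibers}
For every $f\in\mathcal C^\infty(\Sigma,\R)$ and every $y\in\CP$, we have in probability
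$$\sum_{u(x)=y}f(x)-\int_\Sigma f\,u^*\sigma\longrightarrow0,\qquad \sum_{x\in\Crit(u)}f(x)-2\int_\Sigma f\,u^*\sigma\longrightarrow-\int_\Sigma f\kappa .$$
\end{thm}

If we forget the nodes, Theorem \ref{main} gives a central limit theorem on $\M_d(\Sigma)$.

\begin{thm}\label{white}
Let $u$ be drawn from the normalized $L^2$-volume and let $f\in\mathcal C^\infty(\Sigma,\R)$ satisfy $\int f\omega=0$. Then $(2d)^{-1/2}\sum_{x\in\Crit(u)}f(x)$ converges in law to $\mathcal N(0,\int f^2\omega)$.
\end{thm}

This differs from the measure of \cite{anc}, for which these sums are smaller than any power of $d$. A key step towards Theorem \ref{main} is that the interpolation problem, although global, has a local solution.

\begin{thm}\label{local}
For every $\theta\in(0,\frac12)$ there is $c>0$ such that the following holds for large $d$. Let $x\in\Sigma$ and let $u,u'$ be two copies of the model, coupled in any way such that their data coincide within distance $d^{\theta-1/2}$ of $x$. With probability at least $1-d^{-c}$, we have $\mathrm{dist}(u,u')\le d^{-c}$ on the ball of center $x$ and radius $d^{-1/2}\log d$.
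\end{thm}

Here is the idea of the proofs. Given $u$, the nodes form the determinantal process of $H^0(\Sigma,u^*T\CP)$. The curvature of this bundle oscillates at the scale of the distance between nodes, so no Bergman kernel expansion is available. As a substitute, we prove that the Bergman measure minus the curvature is the Laplacian of a local functional of the curvature (Proposition \ref{potential}). This gives Gaussian fluctuations around a conditional mean. To identify that mean we need a law of large numbers for local functionals of $u$, which comes from Theorem \ref{local}. That theorem is proved by inserting one extra node, which creates a half-integer order of vanishing, and then applying the Schwarz lemma.

The $L^2$-volume is the Gibbs measure of a gas of lumps in the $\CP$ sigma model, in the approach of Manton \cite{man}; see Speight \cite{spe}. Its total mass was conjectured by Baptista \cite{bap} and computed by Liu \cite{liu}. The solutions of the interpolation problem are counted by Tevelev degrees \cite{cps}. We know of no earlier result on the critical points of a typical map for this measure.

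Gaussian free field limits for determinantal processes attached to powers of a fixed regular metric are due to Rider and Vir\'ag \cite{rv}, Ameur, Hedenmalm and Makarov \cite{ahm} and Berman \cite{ber}. Our localization estimate follows the weighted $\bar\partial$ method of Christ \cite{chr} and Delin \cite{del}. The insertion of a fractional flux goes back to Laughlin \cite{lau}. The splitting of a logarithm into a microscopic part and a smooth part is also used in \cite{bdhk}.

The constant in our theorems matches a prediction from the physics of disordered systems. For $\Sigma=\CP$, write $u=[P_0:P_1]$ and $\Psi=(P_0,P_1)/\prod(z-x_i)^{1/2}$. This is a zero mode of a two-component Dirac operator, with half a flux quantum at each $x_i$ and a random direction $y_i$ of blow-up. For $\sigma$ the round form, Theorems \ref{main} and \ref{fibers} say that $\log\|\Psi\|$ converges, modulo constants, to a Gaussian field of covariance $-\frac18\log|z-z'|$. This is the covariance predicted by conformal field theory for the critical wave function in a strong random $SU(2)$ gauge field, see \cite{ckt,mcw} and \cite[Equation (21)]{caux}. We make no claim about the white noise gauge field considered in those papers.

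Section \ref{framework} relates the $L^2$-volume to interpolation and to determinantal processes. Section \ref{rough} studies the Bergman measure of a fixed rough metric. Section \ref{estimates} shows that random coverings satisfy the hypotheses of Section \ref{rough} and establishes locality. The four theorems are deduced in Section \ref{proofs}.

\section{Framework and the $L^2$ probability measure on $\M_d(\Sigma)$}\label{framework}

We put $\ddc=\frac{i}{2\pi}\partial\bar\partial$, so that $\ddc\log|z|^2=\delta_0$ and $\Dir(f)=-\int f\,\ddc f$. We write $m(f)$ for the integral of $f$ against a measure $m$. In a chart, $\dd A$ is the Lebesgue measure, $B(a,s)$ is a Euclidean disc, $\omega=w\,\dd A$ and $\kappa=-\ddc\log w$. The word \emph{ball} refers to the Riemannian distance, and $tB$ is the concentric dilate of $B$.

On $\CP$, we denote by $[y,y']\le1$ the chordal distance and by $\sigma_0$ the round form of mass $1$, and we write $\sigma=e^b\sigma_0$. For a covering $u$ we put $\mu=u^*\sigma_0=\pi^{-1}|\dd u|^2\omega$.

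\subsection{Bergman measures and determinantal processes}

Let $(E,h)$ be a holomorphic Hermitian line bundle over a closed Riemann surface $S$. If $e$ is a local holomorphic frame with $|e|_h^2=e^{-\Phi}$, the curvature is $\nu_h=\ddc\Phi$. A section $\xi=F\,\dd z\otimes e$ of $K_S\otimes E$ defines the measure $|\xi|_h^2=|F|^2e^{-\Phi}\dd A$, of total mass $\|\xi\|_h^2$. We allow $h$ to be a smooth metric multiplied by a continuous nonnegative function with finitely many zeros.

Let $\xi_1,\dots,\xi_p$ be an orthonormal basis of $H^0(S,K_S\otimes E)$. The \emph{Bergman measure} is
$$\beta_h=\sum_j|\xi_j|_h^2=\sup\big\{|\xi|_h^2:\ \xi\text{ holomorphic},\ \|\xi\|_h\le1\big\}.$$
Its density in a chart is denoted by $\rho$. For a disc $B$, the same supremum over holomorphic sections on $B$ defines a measure $\beta_h^B\ge\beta_h$ on $B$. It depends only on the curvature current of $h$ on $B$. Moreover
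\begin{equation}\label{compare}
e^{-\delta}h\le h'\le e^\delta h\ \text{ on }B\quad\Longrightarrow\quad e^{-2\delta}\beta^B_h\le\beta^B_{h'}\le e^{2\delta}\beta_h^B .
\end{equation}

The \emph{determinantal process} of $h$ is $X=\sum_{i\le p}\delta_{x_i}$, where $(x_i)$ has law $|\det\xi_j(x_i)|_h^2/p!$. We use three standard properties.
\begin{enumerate}
\item[(D1)] $\E X=\beta_h$. The intensity of pairs of distinct points is $\rho(x)\rho^x(z)$, where $\rho^x$ is the Bergman density of the subspace of sections vanishing at $x$.
\item[(D2)] The number of points in a set $B$ is distributed as a sum of independent Bernoulli variables. Their parameters are the eigenvalues of the Hermitian form $\xi\mapsto\int_B|\xi|_h^2$, see \cite{hkpv}.
\item[(D3)] $\E e^{tX(f)}$ is the Gram determinant of $(\xi_j)$ for $e^{tf}h$. The logarithmic derivative in $t$ of this determinant is $\beta_{e^{tf}h}(f)$.
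\end{enumerate}

\subsection{$L^2$-volume and interpolation}

For $d>2g$, the space $\M_d(\Sigma)$ is a smooth quasi-projective variety of dimension $n$. Let $h_u$ be the metric induced by $\sigma$ and $\omega$ on $E=u^*T\CP\otimes T\Sigma$. Then $K_\Sigma\otimes E=u^*T\CP$, and $\|\cdot\|_{h_u}$ is the $L^2$-metric. We have
\begin{equation}\label{hu}
h_u=e^{b\circ u}h_0,\qquad \nu_{h_0}=2\mu+\kappa .
\end{equation}

\begin{prop}\label{interp}
For almost all data, the interpolation problem has the same finite positive number of solutions. If the data are independent with law $\omega\otimes\sigma$ and $u$ is a uniformly chosen solution, then $u$ is distributed according to the normalized $L^2$-volume. Given $u$, the measure $X=\sum\delta_{x_i}$ is the determinantal process of $h_u$.
\end{prop}

\begin{proof}
The map $\mathrm{Ev}:\M_d(\Sigma)\times\Sigma^n\to(\Sigma\times\CP)^n$, $(u,(x_i))\mapsto(x_i,u(x_i))_i$, is a morphism between varieties of the same dimension. Let $\xi_1,\dots,\xi_n$ be an orthonormal basis of $T_u\M_d(\Sigma)$. For fixed nodes, the differential of $u\mapsto(u(x_i))_i$ has matrix $(\xi_j(x_i))$. Therefore
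$$\mathrm{Ev}^*(\omega\otimes\sigma)^{\otimes n}=|\det\xi_j(x_i)|^2_{h_u}\ \dd\mathrm{Vol}_{L^2}(u).$$
This form is not zero. So $\mathrm{Ev}$ is dominant, and over a Zariski open set it is an unramified covering of some finite degree $N_d\geq1$. The joint law of $u$ and the nodes is the displayed form divided by $N_d$. The integral of $|\det\xi_j(x_i)|^2_{h_u}$ over $\Sigma^n$ equals $n!$ for every $u$, which gives both assertions.
\end{proof}

The proof shows that the total volume is $N_d/n!$. Baptista's formula therefore amounts to $N_d=2^g$. We will not need this value.

\section{Bergman measures of rough metrics}\label{rough}

From now on $d$ is large. We use the scales
$$L=\log d,\qquad \ell=L^2d^{-1/2},\qquad r=L^4d^{-1/2},\qquad r_1=L^{14}d^{-1/2}.$$
The letters $c,C$ denote positive constants independent of $d$. The constants in a conclusion depend only on those in the hypotheses and on the fixed geometric data. A quantity is \emph{negligible} if it is uniformly $O(d^{-K})$ for every $K$. A measure is negligible if its density is.

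\begin{defn}
Let $S$ carry a fixed volume form $\omega$. A metric $h$ is \emph{regular} if $h=e^{f_1+f_2}h_0$, with $f_1,f_2,h_0$ smooth, and if the curvature $\nu_0$ of $h_0$ and the functions $f_1,f_2$ satisfy
\begin{gather}
|f_1|\le C,\qquad|\nabla f_2|\le C/r,\qquad-C\omega\le\nu_0\le d^C\omega,\label{R1}\\
\int_S\varphi^2\omega\le C\ell^2\int_S\big(|\nabla\varphi|^2\omega+\varphi^2\nu_0\big)\quad\text{for all real Lipschitz functions }\varphi.\label{R2}
\end{gather}
It is \emph{tame} if moreover $\beta_h(B)\le CL^8$ for every ball $B$ of radius $r$.
\end{defn}

Since $\ell\to0$, regularity is preserved under tensor product with a bundle of bounded curvature.

\subsection{Localization}

\begin{prop}\label{localization}
Let $h$ be regular and let $B=B(a,R)$ be a disc in a fixed chart, with $R\asymp r$. Let $W:S\to[0,d^C]$ be continuous with finitely many zeros. Assume that $W\asymp W_0(|z-a|/R)^{2t}$ on $B$, where $t\in[0,1]$ and $W_0\ge d^{-C}$ is a constant. Then, on $\frac12B$,
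$$c\,r^{-2}(|z-a|/R)^{2t}\,\dd A\le\beta_{Wh}\le\beta^B_{Wh}\le(1+\varepsilon_d)\beta_{Wh}\le d^C\dd A,$$
where $\varepsilon_d$ is negligible.
\end{prop}

\begin{proof}
\textbf{Step 1: solving $\bar\partial$.} Let $\eta$ be smooth with $|\nabla\eta|\le CL^{3/2}/r$, so that $\ell|\nabla\eta|\le CL^{-1/2}$. We claim that every smooth $(0,1)$-form $G$ with values in $K_S\otimes E$ can be written $G=\bar\partial v$ with
\begin{equation}\label{dbar}
\|e^{-\eta}v\|_h\le C\ell\,\|e^{-\eta}G\|_h.
\end{equation}
We absorb $f_1$ in the constant and $f_2$ in $\eta$, so that $h=h_0$. Write a test form as $\phi\,\omega$, with $\phi$ a section of $E$. The Bochner--Kodaira identity, the inequality $|\nabla|\phi||\le|\nabla\phi|$ and \eqref{R1}--\eqref{R2} give
$$\|\bar\partial^*(\phi\,\omega)\|^2=c\int_S\big(|\nabla\phi|^2\omega+2\pi|\phi|^2\nu_0\big)\ge c\,\ell^{-2}\|\phi\,\omega\|^2 .$$
We apply this to $e^\eta\phi$ and absorb the term containing $\nabla\eta$. We get $\|e^\eta\bar\partial^*(\phi\,\omega)\|\ge c\,\ell^{-1}\|e^\eta\phi\,\omega\|$, and \eqref{dbar} follows by duality.

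\textbf{Step 2: pointwise bounds.} Dividing $W$ by $W_0$, we assume $W_0=1$. Norms and products without subscript are now taken on $B$ for the metric $Wh$. Fix $z\in\frac12B$. By \eqref{R1}, on a disc of radius $d^{-C}$ around $z$ there is a frame in which the weight of $h$ is bounded. Apply the mean value property on an annulus of this size, centered at $z$ and staying at a comparable distance from $a$. For holomorphic $\xi$ we get
\begin{equation}\label{point}
|\xi|_h^2(z)/\dd A\le d^C\int_{0.6B}|\xi|^2_{Wh}.
\end{equation}
Let $\xi_0$ be the section of norm $1$ on $B$ which is extremal at $z$, so that $\langle\xi,\xi_0\rangle=\xi(z)/\xi_0(z)$ for all holomorphic $\xi$.

The Ohsawa--Takegoshi theorem \cite{ot} says that, for $\Phi$ subharmonic on $B(z,2R)$, there is a holomorphic $F$ with $F(z)=1$ and $\int|F|^2e^{-\Phi}\dd A\le CR^2e^{-\Phi(z)}$. On this disc the weight of $h$ is subharmonic up to a bounded function, and $W\le C$ on $B$. Hence $|\xi_0|_h^2(z)\ge cr^{-2}\dd A$. With \eqref{point}, this gives the stated lower and upper bounds for $\beta^B_{Wh}$, and also
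\begin{equation}\label{functional}
|\langle\xi,\xi_0\rangle|\le d^C\|\one_{0.6B}\,\xi\|\qquad\text{for holomorphic }\xi .
\end{equation}

\textbf{Step 3: decay of $\xi_0$.} Take $\eta$ equal to $0$ on $0.6B$ and to $L^{3/2}$ outside $0.7B$. Solve $\bar\partial v=\xi_0\,\bar\partial e^{2\eta}$ by \eqref{dbar}. Since $W\asymp1$ on the support of $\nabla\eta$, we have $\|e^{-\eta}v\|\le CL^{-1/2}\|e^\eta\xi_0\|$. The section $e^{2\eta}\xi_0-v$ is holomorphic on $B$, so \eqref{functional} gives
$$\|e^\eta\xi_0\|^2=\langle v,\xi_0\rangle+\langle e^{2\eta}\xi_0-v,\xi_0\rangle\le\tfrac12\|e^\eta\xi_0\|^2+d^C\big(1+\|e^\eta\xi_0\|\big).$$
Thus $\|e^\eta\xi_0\|\le d^C$, and the norm of $\xi_0$ outside $0.7B$ is negligible.

\textbf{Step 4: extension.} Cut $\xi_0$ off between $0.7B$ and $0.8B$, and correct the result by \eqref{dbar} with $\eta=0$. The correction has negligible norm for $h$, hence also for $Wh$. We obtain a global holomorphic section $\xi$ for which $\|\xi\|_{Wh}-1$ and $\langle\xi,\xi_0\rangle-1$ are negligible. This proves the remaining inequality.
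\end{proof}

\subsection{A local potential for the Bergman measure}

Fix concentric coordinate discs $D''\Subset D'\Subset D$ in $\Sigma$, with a coordinate defined near $\overline D$. For $x\in D'$ put $R_x=r/\sqrt{w(x)}$ and $B_x=B(x,R_x)$.

\begin{defn}
For $t\in[0,1]$, let $\beta_{x,t}=\beta^{B_x}_{|z-x|^{2t}h}$ and $\cl_{x,t}=\one_{\frac12B_x}(\beta_{x,t}-\beta_{x,0})$. We define
$$Q(x)=\int_0^1\cl_{x,t}\Big(\log\frac{|z-x|^2}{R_x^2}\Big)\dd t,\qquad M(x)=\log\Big(R_x^2\,\frac{\beta_{x,0}}{\dd A}(x)\Big)-Q(x).$$
\end{defn}

The measure $\cl_{x,t}$ is the charge displaced by a flux $t$ inserted at $x$. The number $M(x)$ depends only on the curvature of $h$ on $B_x$, transported to the unit disc by $z\mapsto(z-x)/R_x$.

\begin{prop}\label{potential}
Let $h$ be a tame metric over $\Sigma$.
\begin{enumerate}
\item There is a smooth function $U$ on $D'$ such that
$$\beta_h=\nu_h-\tfrac12\kappa+\ddc U,\qquad U=M+O(d^{-1/3}).$$
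\item The quantity $\int_0^1\cl_{x,t}(1)\,\dd t+\frac12$ is negligible.
\item If $h$ is multiplied on $B_x$ by a function with values in $[e^{-\delta},e^\delta]$, where $\delta\le1$, then $M(x)$ changes by at most $CL^9\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: reduction to the sphere.} Regard $D$ as a subset of $\CP$ and choose discs $D'\Subset D_1\Subset D_2\Subset D_3\Subset D$. Let $\chi_1,\chi_2,\chi_3$ be cutoffs with values in $[0,1]$, with $\chi_j=1$ on $D_j$ and $\chi_j$ supported in the next disc. Choose $\tau\in[d,d+C]$ so that
$$\tilde\nu_0=\chi_3\nu_0+\tau(1-\chi_1)\sigma_0$$
has integer mass. This form is the curvature of a metric $\tilde h_0$ on a line bundle over $\CP$. After normalizing $f_2$ to vanish at some point, put $\tilde h=e^{\chi_3(f_1+f_2)}\tilde h_0$.

Condition \eqref{R1} holds for $\tilde h$. To check \eqref{R2}, apply \eqref{R2} on $\Sigma$ to $\chi_2\varphi$, and bound $(1-\chi_2)\varphi$ using $\tau\ge\ell^{-2}$. The errors are $O(\ell^2\int\varphi^2\sigma_0)$ and can be absorbed. So $\tilde h$ is regular, and it has the same curvature as $h$ on $D_1$. By Proposition \ref{localization}, the measure $\beta_h-\beta_{\tilde h}$ is negligible near $\overline{D'}$, and so is the logarithmic potential of its restriction to $D'$. We may therefore replace $h$ by $\tilde h$, keeping the function $w$ on $D$.

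\textbf{Step 2: moving a zero.} The sections are now the polynomials of degree less than some integer $p$, with a weight $e^{-\Phi}\dd A$. Let $\beta=\rho\,\dd A$ be their Bergman measure and $Z$ the Gram determinant of $1,\dots,z^{p-1}$. Take $x,y\in D'$ with $|x-y|\ge c$, and put
$$W_t=|z-x|^{2-2t}|z-y|^{2t}.$$
For the weight $W_te^{-\Phi}\dd A$, let $Z_t$ be the Gram determinant of $1,\dots,z^{p-2}$ and $\beta_t$ the Bergman measure of their span.

The polynomials $(z-x)z^j$ with $j\le p-2$, together with $1$, form a unimodular basis. The squared distance from $1$ to the polynomials vanishing at $x$ is $e^{-\Phi(x)}/\rho(x)$. Hence $Z_0=Z\rho(x)e^{\Phi(x)}$, and likewise $Z_1=Z\rho(y)e^{\Phi(y)}$. Differentiating $\log Z_t$ as in (D3), we obtain the exact formula
\begin{equation}\label{exact}
(\log\rho+\Phi)(y)-(\log\rho+\Phi)(x)=\int_0^1\beta_t\Big(\log\frac{|z-y|^2}{|z-x|^2}\Big)\dd t .
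\end{equation}

\textbf{Step 3: screening.} The measure $\beta_t$ is the Bergman measure of $E\otimes\mathcal O(-1)$, for a regular metric multiplied by the bounded function $W_t/(1+|z|^2)$. The resulting curvature is $\nu_h-(1-t)\delta_x-t\delta_y$ on the whole sphere. Apply Proposition \ref{localization} to both $\beta_t$ and $\beta$, on $B_x$, on $B_y$, and on a disc of radius $cr$ around each point outside $\frac12B_x\cup\frac12B_y$. We find that
\begin{equation}\label{screen}
\beta_t-\beta-\cl_{x,1-t}-\cl_{y,t}\quad\text{is negligible on }\CP .
\end{equation}
The masses of $\beta_t$ and $\beta$ are $p-1$ and $p$. So $\cl_{x,1-t}(1)+\cl_{y,t}(1)+1$ is negligible. Integrating in $t$ and using three mutually distant points, we obtain (2).

The same relation and tameness give $\beta_{x,t}(\frac12B_x)\le CL^8$. The density of $\beta_{x,t}$ on $\frac12B_x$ is at most $d^C$. Hence the integral of $\log(R_x/|z-x|)$ against $\beta_{x,t}$ on $\frac12B_x$ is at most $CL^9$, and (3) follows from \eqref{compare}.

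\textbf{Step 4: conclusion.} We insert \eqref{screen} in \eqref{exact}. By (2), the two cross terms
$$\int_0^1\cl_{x,1-t}(\log|z-y|^2)\,\dd t,\qquad\int_0^1\cl_{y,t}(\log|z-x|^2)\,\dd t$$
both equal $-\log|x-y|+O(rL^8)$, and they occur with opposite signs. Again by (2), the integral $\int_0^1\cl_{x,t}(\log|z-x|^2)\,\dd t$ equals $Q(x)-\log R_x$ up to a negligible term.

Put $U_\beta(x)=\beta(\log|z-x|^2)$. We have shown that the function
$$x\mapsto U_\beta(x)-\Phi(x)-\log\rho(x)+Q(x)-\log R_x$$
takes the same value at $x$ and $y$, up to $O(d^{-1/3})$. Any two points of $D'$ are distant from a common third point, so this function is constant on $D'$ up to such an error. Thus $U_\beta-\Phi-\frac12\log w=M+\mathrm{const}+O(d^{-1/3})$. The left-hand side, minus the constant, is the required function $U$.
\end{proof}

\subsection{Fluctuations of the determinantal process}

In this subsection $h$ is tame, $\beta=\beta_h$, and $X$ is the determinantal process of $h$. A smooth function $f$, which may depend on $d$, is called \emph{slow} if $|\nabla f|\le C/r_1$ and $\int(|f|+|\nabla f|+|\Delta f|)\,\omega\le C$.

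\begin{prop}\label{gauss}
If $f$ is slow, then $\log\E\,e^{(X-\beta)(f)}=\frac12\Dir(f)+O(L^{-1})$.
\end{prop}

\begin{proof}
For $t\in[0,1]$ the metric $e^{tf}h$ is regular. It is tame by Proposition \ref{localization} and \eqref{compare}. The oscillation of $f$ on $B_x$ is $O(L^{-10})$, so Proposition \ref{potential} gives, on $D'$,
\begin{equation}\label{response}
\beta_{e^{tf}h}-\beta=-t\,\ddc f+\ddc\epsilon_t,\qquad|\epsilon_t|\le CL^{-1}.
\end{equation}
With a fixed partition of unity, we deduce that $(\beta_{e^{tf}h}-\beta)(f)=t\Dir(f)+O(L^{-1})$. Now integrate in $t$ and use (D3).
\end{proof}

We also need logarithmic test functions. Fix a smooth radial probability density $k$ supported in $\{\frac12<|z|<1\}$, and put $k_s=s^{-2}k(\cdot/s)$. Fix $\chi\in\mathcal C_c^\infty(D)$ equal to $1$ near $\overline{D'}$. For $x\in D'$ we define
$$\gamma_{x,s}(z)=(\log|\cdot|^2*k_s)(z-x),\qquad\lambda_x(z)=\log|z-x|^2-\gamma_{x,r_1}(z).$$
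The function $\gamma_{x,s}$ is constant on $B(x,s/2)$. The function $\lambda_x$ is nonpositive and supported in $B(x,r_1)$. For $r_1\le s\le c$, the function $\chi\gamma_{x,s}$ is slow and
\begin{equation}\label{logvar}
\Dir(\chi\gamma_{x,s})=2\log(1/s)+O(1)\le L+O(1).
\end{equation}

\begin{prop}\label{micro}
For $x\in D'$, put $J(x)=L+r^2\rho(x)+\int_{B_x}\frac{r}{|z-x|}\,\beta$. Then
$$|M(x)|+\log\E\,e^{(X-\beta)(\lambda_x)}\le C\log J(x).$$
\end{prop}

\begin{proof}
The function $\Gamma(t)=\log\E\,e^{t(X-\beta)(\lambda_x)}$ is convex on $[0,1]$, with $\Gamma(0)=\Gamma'(0)=0$. Hence $0\le\Gamma(1)\le\Gamma'(1)$.

Put $h_t=e^{-t\chi\gamma_{x,r_1}}h$. Near $\overline{D'}$ we have $e^{t\lambda_x}h=|z-x|^{2t}h_t$, and $h_t$ is a constant multiple of $h$ on $B_x$. As in \eqref{screen}, Proposition \ref{localization} shows that $\beta_{e^{t\lambda_x}h}-\beta_{h_t}-\cl_{x,t}$ is negligible on $B(x,r_1)$.

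We have $\ddc\lambda_x=\delta_x-k_{r_1}(z-x)\dd A$. So \eqref{response}, used on a disc slightly larger than $D'$, gives $(\beta_{h_t}-\beta)(\lambda_x)=O(1)$. By (D3),
$$\Gamma'(t)=\cl_{x,t}(\lambda_x)+O(1).$$
On $B_x$, the function $\lambda_x$ differs from $\log(|z-x|^2/R_x^2)$ by a constant of size $O(\log L)$. Proposition \ref{potential}(2) then gives $\Gamma(1)=Q(x)+O(\log L)$.

On $B_x$, multiplication by $z-x$ identifies the Bergman space of $|z-x|^2h$ with a hyperplane of the Bergman space of $h$. Hence $-\cl_{x,1}$ is a positive measure of mass at most $1$, and it is at most $\beta_{x,0}\le2\beta$. By Jensen's inequality,
$$\Gamma'(1)\le2\log\Big(1+2\int_{B_x}\frac{R_x}{|z-x|}\,\beta\Big)+O(\log L)\le C\log J(x).$$
This bounds $\Gamma(1)$ and $|Q(x)|$. Finally, $c\le R_x^2\beta_{x,0}(x)/\dd A\le CJ(x)$ by Proposition \ref{localization}.
\end{proof}

\section{Estimates for random branched coverings}\label{estimates}

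We return to the random covering of Proposition \ref{interp}, and we write $\beta=\beta_{h_u}$. The estimates below compare the two descriptions of the nodes: they are independent, and they are determinantal given $u$.

\subsection{Derivatives and tameness}

\begin{prop}\label{derivative}
Let $\Lambda=\sup_\Sigma|\dd u|$. Then $\PP(\Lambda>d^2)\le1/d$. Moreover, for fixed $\varepsilon\in(0,\frac12)$ and every ball $B$ of radius $O(r)$,
$$\PP\big(\sup\nolimits_B|\dd u|>d^{1/2+\varepsilon}\big)\le Cd^{-\varepsilon}.$$
\end{prop}

\begin{proof}
Call $p$ a \emph{peak of size $s$} if $|\dd u(p)|=1/s$ and $|\dd u|\le2/s$ on the ball $B_*$ of center $p$ and radius $s$. We will show that $B_*$ has a good chance of containing two nodes. Fix $\alpha\in(0,\frac1{10}]$.

\textbf{Step 1: a singular weight.} By Dufresnoy's inequality \cite[Chapter 6]{hay}, there is an absolute constant $c_0>0$ with the following property. A holomorphic map from a disc to $\CP$ with area less than $c_0$ sends the half-radius disc to a set of diameter less than $\frac12$.

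Fix two caps in $\CP$ at distance at least $\frac12$. Fix coordinate discs $\Delta_1,\dots,\Delta_m$ with disjoint closures, where $m\ge\max(1,g/c_0,4g/\alpha)$. Except with probability $O(e^{-cd})$, each $\frac12\Delta_j$ contains nodes with values in both caps. So the event $\G_0=\{\mu(\Delta_j)\ge c_0\text{ for all }j\}$ has probability $1-O(e^{-cd})$. On $\G_0$, the measure
$$\nu'=\frac{2g}{m}\sum_j\frac{\one_{\Delta_j}\,\mu}{\mu(\Delta_j)}$$
has mass $2g$ and satisfies $\nu'\le2\mu$.

Let $\psi$ be the solution with mean zero of $\ddc\psi=\delta_p+\omega-\kappa-\nu'$. By \eqref{hu}, the curvature of $e^{-\psi}h_0$ is at least $\omega$. Each probability measure in the sum defining $\nu'$ has density at most $C\Lambda^2$, and a point of $\Sigma$ is close to at most one of the discs. Since the Green function is $\log\mathrm{dist}^2+O(1)$, we get
$$-C\le\psi-\log\mathrm{dist}(\cdot,p)^2\le\alpha\log\Lambda+C.$$

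\textbf{Step 2: two sections at a peak.} Let $p$ be a peak of size $s$, and suppose that $s^2\Lambda^\alpha$ is smaller than a suitable constant. Rotate the coordinate $y$ of $\CP$ so that $u(p)=0$. Let $\chi_p$ be a cutoff of fixed size around $p$, and put
$$\xi_j=\chi_p\,\frac{(y^j\partial_y)\circ u}{z-p},\qquad j=1,2.$$
These sections of $u^*T\CP$ are holomorphic near $p$. Their pointwise norms are at most $C\min(s^{-1},|z-p|^{-1})$, so $\|\xi_j\|^2\le C\log\Lambda$. Moreover
$$\int_{B_*}|a_1\xi_1+a_2\xi_2|^2\ge c\,(|a_1|^2+|a_2|^2).$$
Indeed, the maps $\zeta\mapsto u(p+s\zeta)$ form a normal family on a fixed disc. Every limit $\tilde u$ is nonconstant, so $\tilde u/\zeta$ and $\tilde u^2/\zeta$ are linearly independent.

H\"ormander's theorem for singular metrics with curvature at least $\omega$ \cite{dem} gives $v_j$ with $\bar\partial v_j=\bar\partial\xi_j$ and $\int|v_j|^2e^{-\psi}\le C\int|\bar\partial\xi_j|^2e^{-\psi}\le C$. Thus $\|v_j\|^2\le C\Lambda^\alpha$ and $\int_{B_*}|v_j|^2\le Cs^2\Lambda^\alpha$. The holomorphic sections $\xi_j-v_j$ therefore span a plane on which $\int_{B_*}|\xi|^2\ge c\Lambda^{-\alpha}\|\xi\|^2$. By (D2) and the min-max principle,
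\begin{equation}\label{pair}
\PP\big(X(B_*)\ge2\mid u\big)\ge c\Lambda^{-2\alpha}.
\end{equation}

\textbf{Step 3: comparison with independent nodes.} The probability that two nodes are within distance $2s$ is $O(d^2s^2)$. A maximum point of $|\dd u|$ is a peak of size $1/\Lambda$. So \eqref{pair} with $\alpha=\frac1{10}$ gives $\PP(\G_0,\ T\le\Lambda\le2T)\le Cd^2T^{-9/5}$. Summing over dyadic $T\ge d^2$ proves the first assertion.

Suppose now that $|\dd u|>d^{1/2+\varepsilon}$ at a point of $B$. If this point is not a peak, move to a point of its ball $B_*$ where $|\dd u|$ is more than twice as large, and repeat. We reach a peak of size at most $d^{-1/2-\varepsilon}$ within distance $r$ of $B$. The probability that two nodes within distance $2r$ of $B$ are $2d^{-1/2-\varepsilon}$-close is $O(L^8d^{-2\varepsilon})$. On $\G_0\cap\{\Lambda\le d^2\}$ we apply \eqref{pair} with $\alpha=\varepsilon/5$, which proves the second assertion.
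\end{proof}

\begin{prop}\label{good}
There is an event $\G$, depending only on $u$ and of probability at least $1-2/d$, on which $\Lambda\le d^2$ and $h_u$ is tame with deterministic constants.
\end{prop}

\begin{proof}
If $\Lambda\le d^2$, then \eqref{R1} follows from \eqref{hu}. To prove \eqref{R2}, cover $\Sigma$ by balls of radius $L/\sqrt d$ whose doubles have bounded overlap. Except with negligible probability, each of these balls $B$ contains two nodes whose values are at distance at least $\frac12$.

Regard $u$ as a map to a round sphere in $\R^3$. Given $\varphi$, put $F=(\varphi,\varphi u)$, let $(a,v)$ be the mean of $F$ on $2B$, and put
$$I=\int_{2B}|\nabla F|^2\omega\le C\int_{2B}\big(|\nabla\varphi|^2\omega+\varphi^2\mu\big).$$
Apply the Poincar\'e inequality on the $O(L)$ dyadic balls centered at one of the two nodes, with radii between $d^{-3}$ and $L/\sqrt d$. The mean of $|F-(a,v)|$ on the smallest ball is at most $CL\sqrt I$. Hence there is a point $z$ within distance $d^{-3}$ of the node at which $|v-a\,u(z)|\le CL\sqrt I$.

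Since $\Lambda\le d^2$, the values of $u$ at the two points so obtained are at distance at least $\frac14$. So $|a|\le CL\sqrt I$. One more use of the Poincar\'e inequality gives $\int_B\varphi^2\omega\le C\ell^2I$. Summing over the balls and absorbing $\kappa$, we obtain \eqref{R2}.

Finally, let $B$ be a ball of radius $r$. If $C_1$ is large, the binomial variable $X(B)$ exceeds $C_1L^8$ with negligible probability. Given $u$, its mean is $\beta(B)$ and its variance is at most $\beta(B)$, by (D2). So if $\beta(B)\ge2C_1L^8$, then $X(B)>C_1L^8$ with conditional probability at least $\frac12$. Hence $\PP(\beta(B)\ge2C_1L^8)$ is negligible. We conclude by covering $\Sigma$ with $O(d)$ such balls.
\end{proof}

On $\G$, the results of Section \ref{rough} apply to $h_u$, conditionally on $u$.

\begin{prop}\label{small}
For $x\in D'$, $y\in\CP$ and $\tau>0$, we have $\E J(x)\le CL^8$ and
$$\PP\big(\G,\ [u(x),y]<\tau\big)\le CL^8\tau^2,\qquad\PP\big(\G,\ |\dd u(x)|<\tau\sqrt d\big)\le CL^{24}\tau^2 .$$
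\end{prop}

\begin{proof}
We compute the one-point and two-point intensities of the data, first by (D1) and then by independence. This gives
$$\E\rho(x)\le Cd,\qquad\E\big[\one_{[u(x),y]<\tau}\,\rho(x)\big]\le Cd\tau^2,\qquad\E\big[\one_{[u(x),u(z)]<\delta}\,\rho(x)\rho^x(z)\big]\le Cd^2\delta^2 .$$
These bounds hold almost everywhere, hence everywhere by Fatou's lemma. The first one bounds $\E J(x)$. On $\G$ we have $\rho(x)\ge cr^{-2}$, so the second one gives the estimate for $u(x)$.

The density $\rho^x$ is the Bergman density of $E\otimes\mathcal O(-x)$, for a regular metric multiplied by a function comparable to $\mathrm{dist}(\cdot,x)^2$. By Proposition \ref{localization} with $t=1$, on $\G$ we have $\rho^x(z)\ge c|z-x|^2r^{-4}$ for $z\in\frac12B_x$. Take $\delta=\tau\sqrt d\,\mathrm{dist}(x,z)$. Then $\PP(\G,\ [u(x),u(z)]<\delta)\le Cd^3r^6\tau^2$. Let $z\to x$ and use Fatou's lemma again.
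\end{proof}

\subsection{Locality of the interpolation}

On $\G$ we define, for $x\in D'$,
$$V(x)=(X-\beta)\big(\chi\log|z-x|^2\big)+U(x)-\tfrac12\log w(x)-b(u(x)).$$
By Proposition \ref{potential} and \eqref{hu},
\begin{equation}\label{ddcV}
\ddc V=X-2\mu\quad\text{on }D'.
\end{equation}

\begin{prop}\label{tails}
Let $|t|\le1$ and $r_1\le s\le c$, and suppose that $B(x,s)\subset D'$. Then
$$\E\big[\one_\G\,e^{t\,V*k_s(x)}\big]\le L^Cd^{t^2/2}.$$
Moreover, for every $\varepsilon\in(0,1)$ there is $c>0$ such that $\PP(\G,\ V(x)>\varepsilon L)\le d^{-c}$ for all $x\in D'$.
\end{prop}

\begin{proof}
We have $V*k_s(x)=(X-\beta)(\chi\gamma_{x,s})+U*k_s(x)+O(1)$. Tameness gives $J*k_s\le CL^8$. By Proposition \ref{micro} and the concavity of the logarithm, $|U*k_s|\le C\log L$. The first assertion now follows from Proposition \ref{gauss} and \eqref{logvar}.

For the second assertion, write
$$V(x)=(X-\beta)(\lambda_x)+(X-\beta)(\chi\gamma_{x,r_1})+M(x)+O(1).$$
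Since $\E J(x)\le CL^8$, the right-hand side in Proposition \ref{micro} is at most $\varepsilon L/8$, except with probability $d^{-c}$. For such $u\in\G$ we apply the exponential Markov inequality. The first term exceeds $\varepsilon L/3$ with conditional probability at most $d^{-\varepsilon/5}$. The second one does so with conditional probability at most $Cd^{-\varepsilon^2/18}$.
\end{proof}

\begin{prop}\label{locality}
Fix $\theta\in(0,\frac12)$ and put $s=d^{\theta-1/2}$. Let $x,x'\in D''$ and $T(z)=x'+\tau(z-x)$, with $\tau\asymp1$. Let $u,u'$ be two copies of the model on the same probability space. Let $\mathcal E$ be the event that $T$ carries the data of $u$ in $B(x,s)$ onto the data of $u'$ in $T(B(x,s))$. Then
$$\PP\Big(\mathcal E,\ \sup_{2B_x}\,[u,u'\circ T]>d^{-c}\Big)\le d^{-c}.$$
\end{prop}

\begin{proof}
Put $s_1=d^{\theta/3-1/2}$, $s_2=d^{2\theta/3-1/2}$, $s_3=s/10$, $a=x+s_2$ and $\varepsilon=\theta/12$.

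\textbf{Step 1: an extra node.} In the data of $u$, replace $x_1$ by an independent point $x_*$, whose law is $\omega$ conditioned on $I=B(a,s_1)$. Let $u_*$ be a uniformly chosen solution for the new data. The new system has the law of the model conditioned on $x_1\in I$. Since $n\omega(I)\ge1$, every event $\mathcal F$ which is symmetric in the data has, for the new system, probability
\begin{equation}\label{contig}
\frac{\E[\one_{\mathcal F}X(I)]}{n\,\omega(I)}\le\sqrt{2\,\PP(\mathcal F)} .
\end{equation}

Fix $z_0\in2B_x$. By Propositions \ref{good} and \ref{tails}, Markov's inequality and \eqref{contig}, the following statements hold except with probability $O(d^{-c})$.
\begin{itemize}
\item The node $x_1$ is outside $B(x,s)$, and the three maps $u,u',u_*$ lie in $\G$.
\item Each of the three potentials $\tilde V\in\{V,V'\circ T,V_*\}$ satisfies $\tilde V(z_0)\le\varepsilon L$.
\item For each of them and for $j\in\{1,3\}$, the mean of $\exp(-\varepsilon\tilde V*k_{s_j})$ on $B(a,2s_j)$ is at most $d^{\varepsilon^2}$.
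\end{itemize}
We assume these statements and the event $\mathcal E$.

\textbf{Step 2: the Schwarz lemma.} Let $(\tilde u,\tilde V)$ be either $(u,V)$ or $(u'\circ T,V'\circ T)$. We bound the distance between $u_*(z_0)$ and $\tilde u(z_0)$, so we may assume that $u_*\not\equiv\tilde u$. On $B(x,s)$, the nodes of $\tilde u$ are $X$ and those of $u_*$ are $X+\delta_{x_*}$. The divisor $Y$ of solutions of $u_*=\tilde u$ satisfies $Y\ge X$. The Poincar\'e--Lelong formula gives $\ddc\log[u_*,\tilde u]^2=Y-\mu_*-\tilde\mu$. With \eqref{ddcV}, we find
$$\ddc\log\Big(|z-x_*|\,[u_*,\tilde u]^2\,e^{-(V_*+\tilde V)/2}\Big)=Y-X .$$
The right-hand side is an effective divisor. So there is a holomorphic function $F$ on $B(x,s)$ with
\begin{equation}\label{F}
|F|^2=|z-x_*|\,[u_*,\tilde u]^2\,e^{-(V_*+\tilde V)/2}.
\end{equation}

Let $j\in\{1,3\}$. Since $\log|F|$ is subharmonic and $[u_*,\tilde u]\le1$, we have on $B(a,2s_j)$
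$$|F|^{2\varepsilon}\le(4s_j)^\varepsilon\exp\big(-\tfrac\varepsilon2(V_*+\tilde V)*k_{s_j}\big).$$
Hence the mean of $|F|^{2\varepsilon}$ on this disc is at most $(4s_j)^\varepsilon d^{\varepsilon^2}$. By subharmonicity, $|F|^2\le Cs_jd^\varepsilon$ on $B(a,s_j)$. The Schwarz lemma, applied to $F-F(a)$ on $B(a,s_3)$, now gives
$$|F(z_0)|^2\le Cd^\varepsilon\big(s_1+s_2^2/s_3\big)\le Cd^\varepsilon s_1 .$$
Since $|z_0-x_*|\ge s_2/2$, it follows from \eqref{F} that
$$[u_*,\tilde u]^2(z_0)\le Cd^{2\varepsilon}s_1/s_2=Cd^{-\theta/6}.$$

\textbf{Step 3: uniformity.} By the triangle inequality, there is $c_1\in(0,1)$ such that $\PP(\mathcal E,\ [u,u'\circ T](z_0)>d^{-c_1})\le d^{-c_1}$ for every $z_0\in2B_x$. Apply this on a net of mesh $d^{-1/2-c_1/4}$, which has $O(L^8d^{c_1/2})$ points. Between the points of the net, use Proposition \ref{derivative} with exponent $c_1/8$.
\end{proof}

\subsection{Averages of local observables}

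\begin{prop}\label{lln}
Fix $y\in\CP$ and $\phi\in\mathcal C^\infty(\CP,\R)$. Let $A$ be one of the random functions
$$M,\qquad\log|\dd u|^2,\qquad\log[u,y]^2,\qquad\phi\circ u,$$
and set $A=0$ outside $\G$. For every $f\in\mathcal C_c^\infty(D'')$, the integral $\int A\,\ddc f$ tends to $0$ in mean square.
\end{prop}

\begin{proof}
On $\G$ we have $J\le d^C$ and $|\dd u|\le d^2$. Propositions \ref{micro} and \ref{small} therefore give
\begin{equation}\label{fourth}
\E A(x)^4\le CL^4.
\end{equation}
Fix $o\in D''$. For $x\in D''$ put $T_x(z)=o+\sqrt{w(x)/w(o)}\,(z-x)$, so that $T_x(B_x)=B_o$. Put $s=d^{-2/5}$.

\textbf{Step 1: matching data give close observables.} Let $u,u'$ be two coupled copies of the model. Suppose that, with probability $1-O(d^{-1/5})$, the map $T_x$ carries the data of $u$ in $T_x^{-1}B(o,s)$ onto the data of $u'$ in $B(o,s)$. We claim that
\begin{equation}\label{close}
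\E|A(x)-A'(o)|^2\le d^{-c}.
\end{equation}
Let $\delta=d^{-c_1}$, with $c_1<1$, be the precision given by Proposition \ref{locality} for $\theta=\frac1{20}$, and put $\Lambda_0=\delta^{-1/8}\sqrt d$. By that proposition and Propositions \ref{derivative}--\ref{small}, the following statements hold except with probability $O(d^{-c})$.
\begin{itemize}
\item Both $u$ and $u'$ lie in $\G$.
\item On $2B_x$, the maps $u$ and $u'\circ T_x$ are $\delta$-close and their derivatives are at most $C\Lambda_0$.
\item We have $|\dd u(x)|\ge\delta^{1/4}\sqrt d$ and $[u(x),y]\ge\delta^{1/2}$.
\end{itemize}
By Cauchy's estimate on discs of radius $c/\Lambda_0$, the spherical derivatives of $u$ and $u'\circ T_x$ differ by $O(\Lambda_0\delta)$ on $B_x$. The differential of $T_x$ at $x$ is an isometry. So $|A(x)-A'(o)|\le C\delta^{1/2}$ for the last three observables.

The curvatures of $h_0$ and $T_x^*h_0'$ have densities differing by $O(\Lambda_0^2\delta+1)=O(d\,\delta^{3/4})$ on $B_x$. This difference has a potential on $B_x$ bounded by $Cr^2d\,\delta^{3/4}$. Thus, after a holomorphic identification of the two bundles over $B_x$, the metrics $h_u$ and $T_x^*h_{u'}$ differ by a factor $\exp O(L^8\delta^{3/4})$. Proposition \ref{potential}(3) gives $|M(x)-M'(o)|\le CL^{17}\delta^{3/4}$. Together with \eqref{fourth}, these bounds prove \eqref{close}.

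\textbf{Step 2: decorrelation.} For $x\in D''$, define $\zeta_i^x=(T_x(x_i),y_i)$ if $x_i\in T_x^{-1}B(o,s)$, and $\zeta_i^x=\varnothing$ otherwise. The image of $\omega$ under $T_x$ has density $w(o)(1+O(s))$ on $B(o,s)$.

If $|x-x'|\ge d^{-1/4}$, the discs $T_x^{-1}B(o,s)$ and $T_{x'}^{-1}B(o,s)$ are disjoint. The law of $(\zeta_i^x,\zeta_i^{x'})$ is then within $O(s^3)$, in total variation, of the law of two independent copies of $\zeta_i^o$. The pairs are independent for different $i$, and $ns^3=O(d^{-1/5})$. So we can couple $u$ with two mutually independent copies $u',u''$ of the model, in such a way that Step 1 applies to $(u,u')$ at $x$ and to $(u,u'')$ at $x'$. With $\bar A=\E A(o)$, it follows from \eqref{fourth} and \eqref{close} that
$$\E\big[(A(x)-\bar A)(A(x')-\bar A)\big]=O(d^{-c}).$$
Finally, $\int A\,\ddc f=\int(A-\bar A)\,\ddc f$. In the second moment of this integral, the pairs with $|x-x'|<d^{-1/4}$ contribute $O(L^2d^{-1/2})$, and the other pairs contribute $O(d^{-c})$.
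\end{proof}

\section{Proofs of the main theorems}\label{proofs}

We write $o_\PP(1)$ for a random variable which tends to $0$ in probability. Recall that $\PP(\G)\to1$.

\begin{proof}[Proof of Theorem \ref{main}]
The Poincar\'e--Lelong formula for the section $\dd u$, and Proposition \ref{potential} combined with \eqref{hu}, give on $D'$
$$\sum_{x\in\Crit(u)}\delta_x=2\mu-\kappa+\ddc\log|\dd u|^2,\qquad\beta=2\mu+\tfrac12\kappa+\ddc(U-b\circ u).$$
Write $f$ as a finite sum of functions supported in discs of the type $D''$. Since $U=M+O(d^{-1/3})$, Proposition \ref{lln} yields
\begin{equation}\label{means}
\sum_{x\in\Crit(u)}f(x)=2\mu(f)-\kappa(f)+o_\PP(1),\qquad\beta(f)=2\mu(f)+\tfrac12\kappa(f)+o_\PP(1).
\end{equation}
Consequently
$$\sum_{x\in\Crit(u)}f(x)-X(f)=-\tfrac32\kappa(f)-(X-\beta)(f)+o_\PP(1).$$
For each fixed $t\in\R$ the function $tf$ is slow. By Propositions \ref{interp} and \ref{gauss},
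$$\E\big[e^{t(X-\beta)(f)}\mid u\big]\longrightarrow e^{t^2\Dir(f)/2}$$
uniformly for $u\in\G$. Hence $(X-\beta)(f)$ converges in law to $\mathcal N(0,\Dir(f))$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibers}]
Choose a smooth function $\phi$ with $\sigma=\sigma_0+\ddc\phi$. Then
$$\sum_{u(x)=y}\delta_x=\mu+\ddc\log[u,y]^2,\qquad u^*\sigma=\mu+\ddc(\phi\circ u).$$
By Proposition \ref{lln}, the integral of $f$ against each of these two measures is $\mu(f)+o_\PP(1)$. Together with \eqref{means}, this proves both limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{white}]
By Proposition \ref{interp}, we may realize $u$ as the interpolant of independent data. By Theorem \ref{main}, the difference between $\sum_{x\in\Crit(u)}f(x)$ and $\sum_if(x_i)$ is tight. The result follows from the classical central limit theorem, since $n\sim2d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
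Cover $\Sigma$ by finitely many discs of the type $D''$. Apply Proposition \ref{locality} with $T$ the identity and with $\theta/2$ in place of $\theta$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ahm} Y. Ameur, H. Hedenmalm and N. Makarov. Fluctuations of eigenvalues of random normal matrices. \emph{Duke Math. J.} 159, 2011.
\bibitem{anc} M. Ancona. Critical points of random branched coverings of the Riemann sphere. arXiv:1905.04043.
\bibitem{bap} J. M. Baptista. On the $L^2$-metric of vortex moduli spaces. arXiv:1003.1296.
\bibitem{ber} R. J. Berman. Determinantal point processes and fermions on polarized complex manifolds: bulk universality. arXiv:0811.3341.
\bibitem{bdhk} P. Bourgade, G. Dubach, L. Hartung and A. Keles. Fisher--Hartwig asymptotics for non-Hermitian random matrices. arXiv:2512.09123.
\bibitem{caux} J.-S. Caux. Exact multifractality for disordered $N$-flavour Dirac fermions in two dimensions. arXiv:cond-mat/9804133.
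\bibitem{ckt} J.-S. Caux, I. I. Kogan and A. M. Tsvelik. Logarithmic operators and hidden continuous symmetry in critical disordered models. \emph{Nuclear Phys. B} 466, 1996.
\bibitem{cps} A. Cela, R. Pandharipande and J. Schmitt. Tevelev degrees and Hurwitz moduli spaces. arXiv:2103.14055.
\bibitem{chr} M. Christ. On the $\bar\partial$ equation in weighted $L^2$ norms in $\C^1$. \emph{J. Geom. Anal.} 1, 1991.
\bibitem{del} H. Delin. Pointwise estimates for the weighted Bergman projection kernel in $\C^n$, using a weighted $L^2$ estimate for the $\bar\partial$ equation. \emph{Ann. Inst. Fourier} 48, 1998.
\bibitem{dem} J.-P. Demailly. Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete. \emph{Ann. Sci. \'Ecole Norm. Sup.} 15, 1982.
\bibitem{hay} W. K. Hayman. \emph{Meromorphic functions}. Clarendon Press, 1964.
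\bibitem{hkpv} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag. Determinantal processes and independence. \emph{Probab. Surv.} 3, 2006.
\bibitem{lau} R. B. Laughlin. Anomalous quantum Hall effect: an incompressible quantum fluid with fractionally charged excitations. \emph{Phys. Rev. Lett.} 50, 1983.
\bibitem{liu} C.-C. Liu. The $L^2$ volume of the space of holomorphic maps from K\"ahler Riemann surfaces to $\C\mathbb P^k$. arXiv:1504.01021.
\bibitem{man} N. S. Manton. Statistical mechanics of vortices. \emph{Nuclear Phys. B} 400, 1993.
\bibitem{mcw} C. Mudry, C. Chamon and X.-G. Wen. Two-dimensional conformal field theory for disordered systems at criticality. \emph{Nuclear Phys. B} 466, 1996.
\bibitem{ot} T. Ohsawa and K. Takegoshi. On the extension of $L^2$ holomorphic functions. \emph{Math. Z.} 195, 1987.
\bibitem{rv} B. Rider and B. Vir\'ag. The noise in the circular law and the Gaussian free field. \emph{Int. Math. Res. Not.}, 2007.
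\bibitem{spe} J. M. Speight. The volume of the space of holomorphic maps from $S^2$ to $\C P^k$. arXiv:1003.5556.
\end{thebibliography}

\end{document}
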